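\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}_2}
\newcommand{\Wr}{\mathsf{W}}
\newcommand{\Rd}{\mathsf{R}}
\newcommand{\sa}[1]{\mathfrak{sa}\left(#1\right)}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
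\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title{A Leaf-Preserving Quantization Theorem for Poisson Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Poisson manifold admits a flabby strict deformation quantization which preserves all of its symplectic leaves. This answers two questions raised by Rieffel in 1998. The closed ideals of our quantized C*-algebras correspond exactly to the closed unions of leaves, their primitive ideals correspond to the closures of leaves, and multiplication by Casimir functions is undeformed. No regularity or integrability is assumed. One step of the proof loosely parallels the thickening of almost multiplicative maps which Latr\'emoli\`ere introduced to approximate quantum metric spaces.
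\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A strict deformation quantization \cite{Rieffel89,Rieffel93} replaces the pointwise product of functions on a Poisson manifold with a family of products whose completions are C*-algebras. A Poisson manifold is partitioned into symplectic leaves, and the orbit method suggests that this partition should reappear as the ideal structure of the quantized algebras. In this paper, we prove that every Poisson manifold has a quantization for which this is the case.

Rieffel made the problem precise in \cite[Definitions 1, 2 and 11]{Rieffel98}. He allows more general parameter sets, as well as deformed involutions, but we will need neither.

\begin{definition}\label{sdq-def}
Let $M$ be a Poisson manifold, and let $\cA$ be a dense *-subalgebra of $C_0(M)$ which is stable under the Poisson bracket. A \emph{strict deformation quantization} of $M$ is given, for each $\hbar\in[0,1]$, by an associative product $\times_\hbar$ and a C*-norm $\|\cdot\|_\hbar$ on $\cA$, with complex conjugation as the involution, such that:
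\begin{enumerate}
\item $\times_0$ and $\|\cdot\|_0$ are the product and the norm of $C_0(M)$,
\item the completions $\A_\hbar$ form a continuous field of C*-algebras, for which the elements of $\cA$ are continuous sections,
\item $\lim_{\hbar\to0}\left\|\hbar^{-1}(f\times_\hbar g-g\times_\hbar f)-i\{f,g\}\right\|_\hbar=0$ for all $f,g\in\cA$.
\end{enumerate}
It is \emph{flabby} when $C_c^\infty(M)\subseteq\cA$. It is \emph{leaf-preserving} when, for each symplectic leaf $L$, the space $\cI_L=\{f\in\cA:f|_L=0\}$ is a *-ideal for all the products $\times_\hbar$, and the common zero set of $\cI_L$ is the closure of $L$.
\end{definition}

Rieffel asks whether a Poisson manifold with a flabby strict deformation quantization always has a leaf-preserving one \cite[Question 12]{Rieffel98}. He also asks whether some Poisson manifold has a strict deformation quantization but no leaf-preserving one \cite[Question 13]{Rieffel98}, and he guesses that such manifolds exist. We show in Theorem (\ref{main-thm}) that the answer to the first question is yes, and that the answer to the second is no. The same theorem determines all the closed ideals of our algebras $\A_\hbar$: there is one for each closed union of leaves, and there are no others.

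Leaf-preserving quantizations were known when the bracket comes from an action of $\R^d$ \cite{Rieffel93,Rieffel98}. Beyond this class, much of the evidence was negative. The quantization of the dual of a nilpotent Lie algebra by group convolution \cite{Rieffel90} usually fails to preserve the leaves. Sheu showed that a quantization of the Poisson--Lie group $SU(2)$ cannot preserve both the leaves and the comultiplication \cite{Sheu95}. Even in the formal setting, Cahen, Gutt and Rawnsley proved that no differential star product on the dual of a semisimple Lie algebra is tangential to all the coadjoint orbits \cite{CGR96}.

A first difficulty is to obtain the correct commutators with operators which act along the leaves, when the dimension of the leaves varies. Li \cite{Li05} obtained the correct commutators on all almost Poisson manifolds with maps of the form $f\mapsto f+\sqrt{\hbar}\,\varphi_\hbar(df)$, where $C_0(M)$ is central; see \cite{NNP03} for earlier work on symplectic manifolds and \cite{SQ26} for a recent approach. Li also proved that, unless the bracket is zero, such maps cannot preserve the involution, and that his maps do not restrict to a strict deformation quantization. We keep the shape of his formula, but we give up centrality. Our coefficients involve a free group, which acts on $M$ by short flows along the leaves.

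A second difficulty is that the range of such a map is not an algebra. Here our approach loosely parallels an idea from noncommutative metric geometry. In \cite[Lemma 5.6]{Latremoliere17}, Latr\'emoli\`ere starts with a map $\psi$ which is almost multiplicative on a finite net of a Lipschitz ball $\mathfrak{L}$. He does not try to make $\psi$ multiplicative. Instead, he adds to $\psi(\mathfrak{L})$ a ball of small radius $\varepsilon$ in the target algebra. This ball absorbs the multiplicative defect, and the thickened set is stable under products, up to controlled constants. In a similar spirit, we thicken the map itself: we discard all but finitely many of a sequence of coordinates, and we add $\varepsilon$ times an isomorphism onto the missing directions. The resulting map is a bijection onto a dense subalgebra. In order to preserve the leaves, the coordinates must be taken along the leaves, with estimates which survive near the zeros of the Poisson tensor.

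We begin by solving the canonical commutation relations approximately over a free group. We then construct our coordinates along the leaves. The following section builds the almost multiplicative maps and thickens them, and the last section computes the ideals and proves our theorem.

\section{Almost canonical commutation relations over a free group}

The result of this section does not involve any manifold. It provides the coefficients of our quantization maps.

\begin{notation}
The self-adjoint part of a *-algebra $\B$ is denoted by $\sa{\B}$, and we write $\Re b=\frac{1}{2}(b+b^*)$ and $\Im b=\frac{1}{2i}(b-b^*)$. The Cuntz algebra $\cO$ is generated by two isometries $S_1,S_2$ with $S_1S_1^*+S_2S_2^*=1$. The *-algebra which they generate is denoted by $\cO^{\mathrm{alg}}$.
\end{notation}

\begin{notation}
Let $d=2n$, and let $\Omega$ be the $d\times d$ matrix whose only nonzero entries are $\Omega_{j,n+j}=1=-\Omega_{n+j,j}$ for $j\leq n$. Let $\F_d$ be the free group on $g_1,\ldots,g_d$, and let $\deg:\F_d\to\Z^d$ be its abelianization map. We set $\G=\cO\otimes C_r^*(\F_d)$, and we let $\G_0$ be the *-subalgebra generated by $\cO^{\mathrm{alg}}$ and $\F_d$.

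The $d$-torus acts on $\G$ by fixing $\cO$ and sending $\gamma\in\F_d$ to $z^{\deg\gamma}\gamma$. Let $\G^\infty$ be the Fr\'echet algebra of smooth elements for this action; $\G_0$ is dense in it by Fej\'er summation. The action defines commuting derivations $\delta_1,\ldots,\delta_d$ of $\G^\infty$ with $\delta_j(\gamma)=\deg_j(\gamma)\gamma$. They vanish on $\cO$ and satisfy $\delta_j(b^*)=-\delta_j(b)^*$.
\end{notation}

\begin{proposition}\label{ccr-prop}
There exist $\kappa_0\in(0,1]$, $C>0$ and continuous maps $b_1,\ldots,b_d$ from $(0,\kappa_0]$ to $\sa{\G^\infty}$ whose values at every $\kappa$ satisfy, for all $j,k$:
\begin{equation}\label{ccr-eq}
\left\|\delta_j(b_k)-\delta_k(b_j)+[b_j,b_k]-i\kappa\Omega_{jk}\right\|\leq C\kappa^2\text{.}
\end{equation}
\end{proposition}

\begin{proof}
We will compress the usual position and momentum operators by a projection which almost commutes with them, once the degree is added to them.

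\setcounter{step}{0}
\begin{step}
We construct a compactly supported projection.
\end{step}

We use the scaling elements of Blackadar and Cuntz \cite{BC82}. Let $\mathcal{P}$ be the algebraic crossed product by $\F_d$ of the algebraic tensor product of $C_c^\infty(\R^d)$ and $\cO^{\mathrm{alg}}$, where $\gamma a\gamma^{-1}=a(\cdot+\deg\gamma)$.

Choose a real $a\in C_c^\infty(\R^d)$ with $a(0)\neq0$ and $\sum_{m\in\Z^d}a(\cdot-m)^2=1$. Choose real smooth functions $c,c'$ such that $c^2+c'^2=1$, $c'a=0$, and both $c$ and $1-c'$ have compact support. There are $\gamma_1,\ldots,\gamma_N\in\F_d$ such that $\sum_l a(\cdot-\deg\gamma_l)^2=1$ on $\supp c$. The isometries $r_l=S_2^lS_1$, for $0\leq l\leq N$, have orthogonal ranges. Set:
\begin{equation*}
x=\sum_{l=1}^N r_l\,a\,\gamma_l\,c\quad\text{and}\quad v=x+c'\text{.}
\end{equation*}
Then $x^*x=c^2$ and $c'x=0$, so $v$ is an isometry in $1+\mathcal{P}$. Hence $p=1-vv^*$ is a projection in $\mathcal{P}$. Since $v^*r_0a=0$, we also have:
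\begin{equation}\label{full-eq}
p\,r_0a=r_0a\text{.}
\end{equation}

\begin{step}
We quantize $p$.
\end{step}

On $L^2(\R^n)$, let $t_j=\sqrt{\kappa}\,x_j$ and $t_{n+j}=-i\sqrt{\kappa}\,\partial/\partial x_j$ for $j\leq n$, so that $[t_j,t_k]=i\kappa\Omega_{jk}$. For $u\in C_c^\infty(\R^d)$, let $\Op(u)$ be the Weyl operator $u(t_1,\ldots,t_d)$. We use the following standard facts \cite[Chapter 4]{Zworski12}. The kernel of $\Op(u)$ is a Schwartz function which depends continuously on $\kappa$, and $\Op(u)^*=\Op(\bar u)$. As $\kappa\to0$, the operator $\Op(u)$ stays bounded and converges strongly to $u(0)$. Last:
\begin{equation*}
\|\Op(u)\Op(u')-\Op(uu')\|=O(\kappa)\quad\text{and}\quad[t_j,\Op(u)]=i\kappa\sum_k\Omega_{jk}\Op(\partial_ku)\text{.}
\end{equation*}
As $\F_d$ is free, phase space translations define a unitary representation $T$ of $\F_d$ with $T_\gamma t_jT_\gamma^*=t_j+\deg_j\gamma$. Thus $T_\gamma\Op(u)T_\gamma^*=\Op(u(\cdot+\deg\gamma))$ and $[t_j,T_\gamma]=-\deg_j(\gamma)T_\gamma$.

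Let $\mathscr{E}$ be the space of Schwartz functions from $\R^n$ to $\G^\infty$, with the inner product $\inner{V}{V'}=\int V^*V'$. The operators $\nabla_j=t_j+\delta_j$ on $\mathscr{E}$ satisfy:
\begin{equation}\label{nabla-eq}
[\nabla_j,\nabla_k]=i\kappa\Omega_{jk}\quad\text{and}\quad\delta_j\inner{V}{V'}=\inner{V}{\nabla_jV'}-\inner{\nabla_jV}{V'}\text{.}
\end{equation}
Let $\K$ be the tensor product of the compact operators on $L^2(\R^n)$ with $\G$. The operators with $\G^\infty$-valued Schwartz kernels form a dense Fr\'echet subalgebra $\K^\infty$ of $\K$. It is stable under the holomorphic functional calculus: inverses of smooth elements for the torus action are smooth, and $(1-y)^{-1}=1+y+y(1-y)^{-1}y$.

Define a linear map $y\mapsto\widehat{y}$ from $\mathcal{P}$ to $\K^\infty$ by sending $uo\gamma$ to $\Op(u)T_\gamma\otimes o\gamma$, where $o\in\cO^{\mathrm{alg}}$. It preserves adjoints, and it is multiplicative up to $O(\kappa)$. Since $T_\gamma\otimes o\gamma$ commutes with $\nabla_j$, we have $\|[\nabla_j,\widehat{y}]\|=O(\kappa)$ for all $y\in\mathcal{P}$.

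For small $\kappa$, the spectrum of $\widehat{p}$ therefore lies within $O(\kappa)$ of $\{0,1\}$. Let $P\in\K^\infty$ be the spectral projection for the part near $1$. The Cauchy integral over the circle $|z-1|=\frac12$ shows that $P$ is continuous in $\kappa$ and that:
\begin{equation}\label{P-eq}
\|[\nabla_j,P]\|=O(\kappa)\text{.}
\end{equation}

\begin{step}
We trivialize $P$.
\end{step}

Fix a Schwartz function $\xi$ of norm one in $L^2(\R^n)$. By Expression (\ref{full-eq}), and since $\Op(a)\xi\to a(0)\xi$, the vector $(1-P)(\xi\otimes r_0)$ tends to $0$. Thus $\inner{\xi\otimes r_0}{P(\xi\otimes r_0)}$ is invertible, and $P$ is full in $\K$, for all $\kappa$ in some interval $(0,\kappa_0]$.

The algebra $\K$ has $\cO$ as a tensor factor. Consequently $K_0(\K)=0$, and all nonzero projections of $\K$ are properly infinite \cite[Proposition 4.5, Theorem 4.16]{KR00}. Full, properly infinite projections with the same $K_0$ class are Murray--von Neumann equivalent \cite[Section 1]{Cuntz81}. So $P$ is equivalent to the projection onto $\xi\otimes\G$.

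By stability under the holomorphic functional calculus, this equivalence can be implemented in $\K^\infty$ at $\kappa_0$, and then carried continuously along the path of projections $P$. We obtain $V\in\mathscr{E}$, continuous in $\kappa$, with $\inner{V}{V}=1$ and $P=V\inner{V}{\cdot}$.

\begin{step}
We compute the commutation relations.
\end{step}

Set $b_j=\inner{V}{\nabla_jV}$, which is self-adjoint by Expression (\ref{nabla-eq}). We have $\nabla_jV=Vb_j+\eta_j$, where $\eta_j=(1-P)[\nabla_j,P]V$ is orthogonal to $V$. Hence:
\begin{equation*}
\delta_j(b_k)=\inner{V}{\nabla_j\nabla_kV}-b_jb_k-\inner{\eta_j}{\eta_k}\text{.}
\end{equation*}
We subtract the same identity with $j$ and $k$ exchanged. Since $\|\eta_j\|=O(\kappa)$ by Expression (\ref{P-eq}), we get Inequality (\ref{ccr-eq}).
\end{proof}

\section{Coordinates along the leaves of a Poisson manifold}

The range of our quantization maps will consist of infinite series whose coefficients are functions. We show in this section that a whole sequence of functions can be written into a single function, and read back, with no exchange of information between distinct leaves.

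\begin{convention}
We fix a second countable Poisson manifold $M$ without boundary. A subset of $M$ is \emph{saturated} when it is a union of leaves, and a \emph{Casimir function} is a smooth function which is constant on each leaf. We let $U$ be the open set where the Poisson tensor is not zero, so each point of $M\setminus U$ is a leaf. Our theorem is trivial for the zero bracket, so we assume that $U\neq\emptyset$. We fix a smooth proper function $h:U\to[0,\infty)$.
\end{convention}

\begin{notation}\label{A-notation}
We embed $M$ in some $\R^n$, with coordinates $x_1,\ldots,x_n$. Let $\partial_j$ be the gradient of $x_j$ on $M$, and let $\pi_{jk}=\{x_j,x_k\}$. Every vector field $X$ equals $\sum_j(Xx_j)\partial_j$, and:
\begin{equation*}
\{f,g\}=\sum_{j,k}\pi_{jk}\,\partial_jf\,\partial_kg\text{.}
\end{equation*}
The Hamiltonian fields $H_j=\sum_k\pi_{jk}\partial_k$ span the tangent spaces of the leaves. For a word $I$ in $\{1,\ldots,n\}$, we let $\partial^I$ be the corresponding product of the $\partial_j$, and we set $|f|_k=\max_{|I|\leq k}\sup|\partial^If|$.

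We let $\cA$ be the Fr\'echet space of all smooth $f$ such that $Df\in C_0(M)$ whenever $D$ is a finite, possibly empty, product of the $\partial_j$ and of the multiplications by the $\pi_{jk}$. It is a *-algebra which is stable under the bracket and contains $C_c^\infty(M)$. It equals $C^\infty(M)$ when $M$ is compact.
\end{notation}

\begin{notation}
Given a locally bounded function $w:U\to[1,\infty)$, we let $\cS$ be the Fr\'echet space of all $c\in C^\infty(U)$ such that, for all $k$:
\begin{equation*}
\mathsf{p}_k(c)=\max_{|I|\leq k}\sup_Uw^k|\partial^Ic|<\infty\text{.}
\end{equation*}
We extend the elements of $\cS$ by zero to $M$. We let $s(\cS)$ be the Fr\'echet space of sequences $(c_j)_{j\geq1}$ in $\cS$ with $\sup_jj^k\mathsf{p}_k(c_j)<\infty$ for all $k$.
\end{notation}

\begin{definition}
A linear map between spaces of functions on $M$, or of families of such functions, is \emph{leafwise} when, for each leaf $L$, it sends the elements which vanish on $L$ to elements which vanish on $L$.
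\end{definition}

The next result is a foliated relative of the sequence space representations of spaces of smooth functions \cite{Vogt83}.

\begin{proposition}\label{coordinates-prop}
The weight $w$ can be chosen so that $\cS$ is a continuously embedded ideal of $\cA$, and so that there exist continuous leafwise maps:
\begin{equation*}
\Wr:s(\cS)\to\cA\quad\text{and}\quad\Rd:\cA\to s(\cS)
\end{equation*}
which commute with complex conjugation, such that $\Rd\Wr$ is the identity and $\Rd$ vanishes on Casimir functions.
\end{proposition}

\begin{proof}
We will store Fourier coefficients as high frequency oscillations inside small, disjoint boxes.

\setcounter{step}{0}
\begin{step}
We choose the boxes.
\end{step}

Near each point of $U$, some $H_j$ does not vanish. Hence $U$ has a locally finite cover by charts $O_1,O_2,\ldots$ with coordinates $(\tau,y)$, where $\tau\in(-1,1)$ and $y$ ranges over a ball, such that each segment $(-1,1)\times\{y\}$ lies in a leaf. We require each $O_k$ to be relatively compact in $U$, and its coordinates to extend to a neighborhood of its closure. Choose real functions $\rho_k\in C_c^\infty(O_k)$ with $\sum_k\rho_k^2=1$. The segments of $O_k$ which meet $\supp\rho_k$ all have diameter at least some $d_k>0$.

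We choose by induction, in each $O_k$, finitely many closed boxes $[\tau',\tau'']\times\overline{B}$ such that:
\begin{itemize}
\item the open balls $B$ cover the projection of $\supp\rho_k$ to the $y$ variable,
\item the boxes are disjoint from each other and from all earlier boxes,
\item their diameters are less than $d_{k'}$ whenever $O_{k'}$ meets $O_k$.
\end{itemize}
This is possible for the following reason. A segment of $O_k$ which meets $\supp\rho_k$ is connected, so it is not covered by finitely many disjoint closed sets of diameter less than $d_k$. It thus passes through a small box which avoids all earlier boxes. By compactness we keep finitely many such boxes, and we shrink their intervals until they are disjoint. A similar selection is used to insert plugs in flows \cite{Wilson66}.

We multiply each $\rho_k$ by functions of $y$, supported in the balls $B$, whose squares sum to $1$ over $\supp\rho_k$. We then enumerate all the boxes by $\alpha=1,2,\ldots$, repeating the charts as needed. We now have a locally finite family of charts $O_\alpha$, disjoint boxes $J_\alpha\times\overline{B_\alpha}\subseteq O_\alpha$, and functions $\rho_\alpha$ with compact support in $(-1,1)\times B_\alpha$, such that $\sum_\alpha\rho_\alpha^2=1$.

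Let $\tau_\alpha$ be the center of the interval $J_\alpha$. For some small $a_\alpha\in(0,1)$, there is a real smooth function $\zeta_\alpha$, supported inside $J_\alpha$ and even about $\tau_\alpha$, such that $\sum_{k\in\Z}\zeta_\alpha(\tau+2\pi ka_\alpha)^2=(\pi a_\alpha)^{-1}$. The functions:
\begin{equation*}
\phi_{\alpha\nu}(\tau)=\zeta_\alpha(\tau)\sin\left(\nu(\tau-\tau_\alpha)/a_\alpha\right)\qquad(\nu\geq1)
\end{equation*}
are then orthonormal in $L^2(J_\alpha)$, and each has integral zero.

\begin{step}
We choose the weight.
\end{step}

Choose $M_\alpha\geq\max\{\alpha,a_\alpha^{-1}\}$ which bounds, in the chart $O_\alpha$, all derivatives of order at most $\alpha$ of $\rho_\alpha$, $\zeta_\alpha$, $h$, the $x_j$, the $\pi_{jk}$, and the coefficients of the $\partial_j$. Their derivatives of any fixed order are then $O(M_\alpha)$. Let $u=\sum_\alpha e^{M_\alpha}1_{O_\alpha}$, which is locally bounded on $U$.

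Choose integers $0\leq l_1<l_2<\cdots$ such that $u\leq2^{l_m}$ on $\{h\leq m+2\}$. Set $h_{-1}=-1$ and $h_0=0$. For $l\geq0$, let $h_{l+1}-h_l$ be $1$ if $l$ is one of the $l_m$, and $2^{-l}$ otherwise. Then $h_l\to\infty$, and $h_{l+1}\leq m+2$ when $l<l_{m+1}$. We define:
\begin{equation*}
w=2^l\quad\text{on }\{h_l\leq h<h_{l+1}\}\text{,}
\end{equation*}
so that $u=O(w)$. For each $N$, we thus have $M_\alpha^N\leq C_Nw$ on $O_\alpha$, with $C_N$ independent of $\alpha$.

Since $h_{l+1}-h_l\geq2^{-l}$, there are real smooth functions $\chi_l$ of $h$, supported in $\{h_{l-1}\leq h\leq h_{l+1}\}$, such that:
\begin{equation*}
\sum_{l\geq0}\chi_l^2=1\quad\text{and}\quad|\chi_l|_k\leq C_k2^{(k+1)l}\text{.}
\end{equation*}
We have $2^{l-1}\leq w\leq2^{l+1}$ on $\supp\chi_l$. Each operator $D$ of Notation (\ref{A-notation}) is a combination of the $\partial^I$ whose coefficients are $O(w)$ on $U$. So, for $c\in\cS$, the series $\sum_l\chi_l^2c$ converges absolutely in $\cA$. This shows that $\cS$ embeds continuously in $\cA$. It is an ideal since $\mathsf{p}_k(fc)\leq2^k|f|_k\mathsf{p}_k(c)$.

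\begin{step}
We define the two maps and prove their continuity.
\end{step}

Let $(e_m)_{m\geq1}$ be the real orthonormal Fourier basis of $L^2(-1,1)$, ordered by frequency. Enumerate the triples $(l,j,m)$, with $l\geq0$ and $j,m\geq1$, by $\nu=1,2,\ldots$ in nondecreasing order of $\max\{2^l,j,m\}$. We identify each triple with its number $\nu$, and we note that:
\begin{equation}\label{nu-eq}
\max\{2^l,j,m\}\leq\nu\leq\max\{2^l,j,m\}^3\text{.}
\end{equation}
For $c\in s(\cS)$, $f\in\cA$ and $y\in B_\alpha$, we set, in the chart $O_\alpha$:
\begin{equation*}
c_{\alpha\nu}(y)=\int(\rho_\alpha\chi_lc_j)(\tau,y)\,e_m(\tau)\,d\tau\quad\text{and}\quad f_{\alpha\nu}(y)=\int f(\tau,y)\,\phi_{\alpha\nu}(\tau)\,d\tau\text{.}
\end{equation*}
Our maps are:
\begin{equation}\label{WR-eq}
\Wr c=\sum_{\alpha,\nu}c_{\alpha\nu}(y)\,\phi_{\alpha\nu}(\tau)\quad\text{and}\quad(\Rd f)_j=\sum_{\alpha,l,m}\rho_\alpha\,\chi_l\,e_m(\tau)\,f_{\alpha\nu}(y)\text{.}
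\end{equation}
Each term belongs to $C_c^\infty(O_\alpha)$, and it is zero unless $\chi_l$ is nonzero somewhere on $O_\alpha$. We only consider such pairs $(\alpha,\nu)$. For them, Step 2 gives, for every $N$:
\begin{equation}\label{absorb-eq}
\alpha^N\leq M_\alpha^N\leq C_N'\nu\text{.}
\end{equation}
In particular, any constant which comes from the chart $O_\alpha$ costs at most one power of $\nu$.

On $\supp\chi_l$, each derivative of $c_j$ decreases faster than any power of $2^lj$. This absorbs the derivatives of $\chi_l$. Integration by parts in $\tau$ then gives arbitrary decay in $m$ as well. For $f_{\alpha\nu}$, integration by parts against the sine gives arbitrary decay in $\nu$ directly. By Inequalities (\ref{nu-eq}) and (\ref{absorb-eq}), for all $k$ and $N$, there are continuous seminorms $\mathsf{n}$ on $s(\cS)$ and $\mathsf{n}'$ on $\cA$, independent of $(\alpha,\nu)$, such that:
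\begin{equation*}
\|c_{\alpha\nu}\|_{C^k(B_\alpha)}\leq\nu^{-N}\mathsf{n}(c)\quad\text{and}\quad\|f_{\alpha\nu}\|_{C^k(B_\alpha)}\leq\nu^{-N}\mathsf{n}'(f)\text{.}
\end{equation*}

Now apply a given seminorm of $\cA$, or of $s(\cS)$, to a term of Expression (\ref{WR-eq}). The remaining factors, including the weights $j^k$ and $w^k$, contribute a fixed power of $\nu$. For $N$ large, the term is thus bounded by $\alpha^{-2}\nu^{-2}$ times a continuous seminorm of $c$, or of $f$. So both series converge absolutely, and both maps are continuous.

\begin{step}
We check the remaining properties.
\end{step}

The boxes are disjoint and the $\phi_{\alpha\nu}$ are orthonormal, so $f=\Wr c$ satisfies $f_{\alpha\nu}=c_{\alpha\nu}$. Fourier inversion then gives $(\Rd\Wr c)_j=\sum_{\alpha,l}\rho_\alpha^2\chi_l^2c_j=c_j$. All our integrals have real kernels and are taken over segments which lie in leaves. Hence $\Wr$ and $\Rd$ commute with conjugation and are leafwise. Last, $\Rd$ vanishes on Casimir functions because $\int\phi_{\alpha\nu}=0$.
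\end{proof}

We fix $w$, $\Wr$, $\Rd$ and the functions $\rho_\alpha$ for the rest of this paper.

\section{Almost multiplicative maps and their thickening}

We now construct the quantized algebras, together with almost multiplicative maps into them. The Poisson tensor need not be a sum of wedge products of vector fields tangent to the leaves, so we begin by approximating it with such sums.

\begin{notation}
We fix a smooth function $\theta:\R\to[0,1]$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Let $\Pi$ be the matrix $(\pi_{jk})$. For $\lambda\geq1$, let $G$ be the antisymmetric matrix $\Pi(\lambda^{-2}+\Pi^T\Pi)^{-1}$, and set, for $j\leq n$:
\begin{equation*}
X_j=\theta(\lambda-h)H_j\quad\text{and}\quad X_{n+j}=\tfrac12\theta(\lambda-h)\sum_kG_{jk}H_k\text{.}
\end{equation*}
These $d=2n$ vector fields depend smoothly on $\lambda$. They have compact support in $U$, and their flows preserve each leaf.
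\end{notation}

We have $\|\Pi^TG\Pi-\Pi\|\leq\frac{1}{2\lambda}$ at every point. Moreover $\{f,g\}\in C_0(U)$ for all $f,g\in\cA$. Therefore, uniformly on $M$:
\begin{equation}\label{bracket-eq}
\sum_{j,k}\Omega_{jk}\,X_jf\,X_kg=\theta(\lambda-h)^2\sum_{j,k}(\Pi^TG\Pi)_{jk}\,\partial_jf\,\partial_kg\xrightarrow{\lambda\to\infty}\{f,g\}\text{.}
\end{equation}

\begin{notation}\label{group-notation}
Let $\Gamma$ be the free group on the following countable set of generators. For $\lambda\geq1$ and $\ell>0$, they act on $C_0(M)$ as indicated:
\begin{enumerate}
\item the generators $g_1,\ldots,g_d$ of $\F_d$, with $g_j\cdot f=f\circ\exp(-\ell X_j)$,
\item two generators $z_1,z_2$ which act trivially,
\item one generator for the flow of each field $\rho_\alpha H_j$ at each rational time.
\end{enumerate}
We let $\Gamma$ act trivially on $\cO$. For a locally closed saturated set $Y$, we set:
\begin{equation*}
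\B(Y)=(C_0(Y)\otimes\cO)\rtimes_r\Gamma\text{,}\quad\text{and}\quad\A=C_0(M)+\B(U)\subseteq\B(M)\text{.}
\end{equation*}
These C*-algebras depend on $(\lambda,\ell)$, and $\G$ lies in the multiplier algebra of $\B(M)$. An element of $\B(M)$ \emph{vanishes} on a set when all of its Fourier coefficients, which are $\cO$-valued functions on $M$, vanish there. For a function $c$ and a multiplier $v$, we write $c\diamond v=\frac12(cv+v^*c)$, so that $(c\diamond v)^*=\bar c\diamond v$.
\end{notation}

We need a dense subalgebra of $\A$ with explicit coordinates. The following elementary lemma deals with $\cO$.

\begin{lemma}\label{Cuntz-lemma}
Let $\mathcal{W}$ be the set of pairs $\omega=(\mu,\mu')$ of finite words in $\{1,2\}$ which do not both end with $2$. Write $S_\omega=S_\mu S_{\mu'}^*$ and $|\omega|=|\mu|+|\mu'|$.
\begin{enumerate}
\item The $S_\omega$ span $\cO^{\mathrm{alg}}$. Each product $S_\omega S_{\omega'}$ is a signed sum of at most $1+|\omega|+|\omega'|$ elements $S_{\omega''}$ with $|\omega''|\leq|\omega|+|\omega'|$.
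\item If $\sum|c_\omega|<\infty$ and $\sum c_\omega S_\omega=0$, then all the scalars $c_\omega$ are zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from the Cuntz relations, by repeated use of $S_{\mu2}S_{\mu'2}^*=S_\mu S_{\mu'}^*-S_{\mu1}S_{\mu'1}^*$.

For Assertion (2), the gauge action lets us assume that $|\mu|-|\mu'|$ is constant on the support of $c$. Suppose that $(\mu,\mu')$ is a shortest pair in this support. Represent $\cO$ on the $\ell^2$ space of infinite words, with $S_j$ adding the prefix $j$. If a pair in the support sends the word $\mu'22\cdots$ to $\mu22\cdots$, then its components are prefixes of these words. So it either equals $(\mu,\mu')$, or both of its components end with $2$, which is excluded. Thus $c_{(\mu,\mu')}$ is a matrix coefficient of the zero operator, a contradiction.
\end{proof}

\begin{lemma}\label{algebra-lemma}
There is a sequence $(v_j)_{j\geq1}$ in the *-algebra generated by $\cO^{\mathrm{alg}}$ and $\Gamma$, with $\|v_j\|\leq2$, such that, for all $(\lambda,\ell)$, the map:
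\begin{equation*}
\Xi:(f,c)\in\cA\oplus s(\cS)\longmapsto f+\sum_{j\geq1}c_j\diamond v_j
\end{equation*}
is a bijection onto a dense *-subalgebra $\cB$ of $\A$. Moreover:
\begin{enumerate}
\item the product of $\cB$, transported by $\Xi$, is continuous,
\item $\Xi$ and its inverse are leafwise,
\item if $\mathcal{V}$ is the real span of those $v_j$ which lie in $\G_0$, then $\Re\mathcal{V}$ is dense in $\sa{\G^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each generator of $\Gamma$ acts by a diffeomorphism with compact support in $U$, so it is bounded for each norm $\mathsf{p}_k$, as is its inverse. List the generators, starting with $g_1,\ldots,g_d$, and give them strictly increasing positive integer lengths. For $m>d$, we require that $2$ raised to the length of the $m$-th generator bounds the operator norms of this generator and its inverse for $\mathsf{p}_0,\ldots,\mathsf{p}_m$. The resulting word length $|\gamma|$ does not depend on $(\lambda,\ell)$, and its balls grow at most exponentially. For each $k$ and each $(\lambda,\ell)$, there is $R_k$ such that:
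\begin{equation}\label{growth-eq}
\mathsf{p}_k(\gamma\cdot c)\leq R_k^{|\gamma|}\,\mathsf{p}_k(c)\qquad(\gamma\in\Gamma,\ c\in\cS)\text{.}
\end{equation}

Let $\mathcal{J}$ be the space of series $\sum c_{\omega,\gamma}S_\omega\gamma$, with $c_{\omega,\gamma}\in\cS$, such that:
\begin{equation*}
\sum_{\omega,\gamma}R^{|\omega|+|\gamma|}\mathsf{p}_k(c_{\omega,\gamma})<\infty\quad\text{for all }k\text{ and all }R\geq1\text{.}
\end{equation*}
By Lemma (\ref{Cuntz-lemma}), such a series vanishes on a set if and only if all the $c_{\omega,\gamma}$ do. By the same lemma and Inequality (\ref{growth-eq}), $\mathcal{J}$ is a Fr\'echet *-algebra. It is dense in $\B(U)$. It is a continuous left $\cA$-module, hence a bimodule by taking adjoints. So $\cB=\cA+\mathcal{J}$ is a dense *-subalgebra of $\A$, and $\cA\cap\mathcal{J}=\cS$.

Replace each pair $\{S_\omega,S_\omega^*\}$ of distinct elements by $\{\Re S_\omega,\Im S_\omega\}$. This gives a basis of $\cO^{\mathrm{alg}}$ which consists of self-adjoint elements $\sigma$, to which we assign the length $|\omega|$. Write $\Gamma\setminus\{1\}$ as a disjoint union $\Gamma_+\cup\Gamma_+^{-1}$. Enumerate the elements $\sigma$, $\sigma\gamma$ and $i\sigma\gamma$, for $\gamma\in\Gamma_+$, as $u_0=1,u_1,u_2,\ldots$ in nondecreasing order of total length. The number of them of length at most $N$ lies between $2^N$ and $C^{N+1}$ for some $C$. So decay faster than every exponential in the length is the same as decay faster than every power of the index. We also have:
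\begin{equation*}
c\diamond(\sigma\gamma)+c'\diamond(i\sigma\gamma)=\tfrac12(c+ic')\,\sigma\gamma+\tfrac12\left(\gamma^{-1}\cdot(c-ic')\right)\sigma\gamma^{-1}\text{.}
\end{equation*}
With Inequality (\ref{growth-eq}), this shows that $(c_0,c)\mapsto c_0+\sum_{j\geq1}c_j\diamond u_j$ is a topological isomorphism from $\cS\oplus s(\cS)$ onto $\mathcal{J}$. It is leafwise in both directions, since $\Gamma$ preserves each leaf.

Set $v_j=1+u_j/j$. The change of coordinates $(f,c)\mapsto(f+\sum_jc_j,(c_j/j)_j)$ is an automorphism of $\cA\oplus s(\cS)$ which is leafwise in both directions. This proves every claim except Assertion (3). Now $v_j\to1$ in $\G^\infty$ along the indices for which $u_j\in\cO$. Hence the closure of $\Re\mathcal{V}$ contains $1$, and then it contains $\Re u_j$ whenever $u_j\in\G_0$. These elements span $\sa{\G_0}$.
\end{proof}

We now use Proposition (\ref{ccr-prop}) to produce the Poisson bracket.

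\begin{proposition}\label{psi-prop}
One can choose $\lambda$ and $\ell$ as continuous functions of $\hbar\in(0,1]$, together with maps $\psi_\hbar(f)=\Xi(f,\mathsf{D}_\hbar f)$ from $\cA$ to $\cB$, such that:
\begin{enumerate}
\item each component of $\mathsf{D}_\hbar$ is a real linear combination of the operators $X_j$ and $X_jX_k$, with coefficients continuous in $\hbar$, and locally in $\hbar$ only finitely many components are nonzero,
\item $\|\psi_\hbar(f)-f\|\leq\eta(\hbar)|f|_2$ for all $f\in\cA$, where $\lim_{\hbar\to0}\eta(\hbar)=0$,
\item $\left\|\psi_\hbar(f)\psi_\hbar(g)-\psi_\hbar(fg)-\frac{i\hbar}{2}\{f,g\}\right\|=o(\hbar)$ for all $f,g\in\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Assertion (3) of Lemma (\ref{algebra-lemma}) and a partition of unity on $(0,\kappa_0]$, we may assume in Proposition (\ref{ccr-prop}), after increasing $C$, that $b_j=\Re\beta_j$. Here $\beta_j\in\mathcal{V}$ is continuous in $\kappa$ and lies locally in a finite dimensional space. Set:
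\begin{equation*}
m_{jk}=b_jb_k+\tfrac12\left(\delta_j(\beta_k^*)-\delta_k(\beta_j)\right)\text{.}
\end{equation*}
Then $m_{jk}^*=m_{kj}$ and $m_{jk}-m_{kj}=\delta_j(b_k)-\delta_k(b_j)+[b_j,b_k]$. In the same manner, we choose $\mu_{jk}=\mu_{kj}\in\mathcal{V}$ such that $\Re\mu_{jk}$ is within $\kappa^2$ of $\frac12(m_{jk}+m_{kj})$. Inequality (\ref{ccr-eq}) gives:
\begin{equation}\label{m-eq}
\left\|m_{jk}-\Re\mu_{jk}-\tfrac{i\kappa}{2}\Omega_{jk}\right\|\leq(C+1)\kappa^2\text{.}
\end{equation}

Let $\kappa$ be a continuous function of $\lambda$ such that $\kappa\sum_j\sup|X_j|^2\to0$ as $\lambda\to\infty$. We define $\psi(f)=f+\ell\,\psi_1(f)+\ell^2\psi_2(f)$, where:
\begin{equation*}
\psi_1(f)=\sum_j(X_jf)\diamond\beta_j\quad\text{and}\quad\psi_2(f)=\tfrac12\sum_{j,k}(X_jX_kf)\diamond\mu_{jk}\text{.}
\end{equation*}
This map has the form required by Assertion (1).

In the following computation, $\ell\leq1$. The implied constants are bounded by a continuous function $K(\lambda)\geq1$, times the norms $|\cdot|_2$ of the functions $f,g$ involved. For each $\gamma\in\F_d$, Taylor's formula gives $\gamma\cdot f=f-\ell\sum_j\deg_j(\gamma)X_jf+O(\ell^2)$. Hence, for each of the elements $b\in\G_0$ which appear above:
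\begin{equation*}
[f,b]=\ell\sum_j(X_jf)\,\delta_j(b)+O(\ell^2)\quad\text{and}\quad[X_kf,b]=O(\ell)\text{.}
\end{equation*}
The Leibniz rule now gives:
\begin{align*}
\psi_1(f)g+f\psi_1(g)-\psi_1(fg)&=\tfrac12\sum_j\left([f,\beta_j^*]\,X_jg-X_jf\,[g,\beta_j]\right)\\
&=\ell\sum_{j,k}X_jf\,X_kg\,(m_{jk}-b_jb_k)+O(\ell^2)\text{,}\\
\psi_1(f)\psi_1(g)&=\sum_{j,k}X_jf\,X_kg\,b_jb_k+O(\ell)\text{,}\\
\psi_2(f)g+f\psi_2(g)-\psi_2(fg)&=-\sum_{j,k}X_jf\,X_kg\,\Re\mu_{jk}+O(\ell)\text{.}
\end{align*}
Consequently:
\begin{equation}\label{defect-eq}
\psi(f)\psi(g)-\psi(fg)=\ell^2\sum_{j,k}X_jf\,X_kg\,(m_{jk}-\Re\mu_{jk})+O(\ell^3)\text{.}
\end{equation}

We set $\ell=\sqrt{\hbar/\kappa}$. We let $\lambda$ be a continuous function of $\hbar$ which tends to infinity so slowly, as $\hbar\to0$, that $K(\lambda)\ell/\kappa\to0$. Assertion (2) follows, and the remainder in Expression (\ref{defect-eq}) is $o(\hbar)$. By Inequality (\ref{m-eq}) and our choice of $\kappa$, the main term is $\frac{i\hbar}{2}\sum_{j,k}\Omega_{jk}X_jf\,X_kg+o(\hbar)$. Expression (\ref{bracket-eq}) then gives Assertion (3).
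\end{proof}

We henceforth write $\A_\hbar$ and $\cB_\hbar$ for the algebras $\A$ and $\cB$ at the parameters $\lambda(\hbar)$ and $\ell(\hbar)$.

The range of $\psi_\hbar$ is only a graph inside $\cB_\hbar$. Our thickening, loosely analogous to the one in \cite[Lemma 5.6]{Latremoliere17}, fills in the rest of this algebra, while it moves each bounded subset of $\cA$ by only $O(\hbar^2)$.

\begin{lemma}\label{thickening-lemma}
For each $\hbar\in(0,1]$, there is a linear bijection $Q_\hbar:\cA\to\cB_\hbar$ which preserves adjoints, such that:
\begin{enumerate}
\item $Q_\hbar$ and its inverse are leafwise,
\item $\Xi^{-1}Q_\hbar$ is a topological isomorphism, and $\hbar\mapsto\Xi^{-1}Q_\hbar(f)$ is continuous for each $f\in\cA$,
\item $\|Q_\hbar(f)-\psi_\hbar(f)\|=O(\hbar^2)$ as $\hbar\to0$, uniformly on bounded subsets of $\cA$,
\item $Q_\hbar(f)=f$ for every Casimir function $f\in\cA$.
\end{enumerate}
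\end{lemma}

\begin{proof}
Let $\varepsilon=\hbar^2$ and $\theta_j=\theta(\varepsilon^{-1}-j)$. For $c\in s(\cS)$, define two sequences by:
\begin{equation*}
c_j'=\theta_jc_j+\varepsilon c_{2j}\quad\text{and}\quad c_j''=\varepsilon c_{2j-1}\text{.}
\end{equation*}
These are the even and odd subsequences of $(\varepsilon+\mathsf{N})c$, where $(\mathsf{N}c)_{2j}=\theta_jc_j$ and $(\mathsf{N}c)_{2j-1}=0$. The operator $\mathsf{N}$ doubles indices, and only finitely many $\theta_j$ are nonzero, so $\mathsf{N}$ is nilpotent. Hence $\varepsilon+\mathsf{N}$ has an inverse which is a polynomial in $\mathsf{N}$, and $c\mapsto(c',c'')$ is an isomorphism from $s(\cS)$ onto $s(\cS)\oplus s(\cS)$.

For $f\in\cA$, we let $c=\Rd f$ and $f'=f+\Wr(c'-c)$, and we set:
\begin{equation*}
Q_\hbar(f)=\psi_\hbar(f')+\Xi(0,c'')=\Xi(f',\mathsf{D}_\hbar f'+c'')\text{.}
\end{equation*}
Since $\Rd\Wr$ is the identity, $f\mapsto(f-\Wr\Rd f,\Rd f)$ identifies $\cA$ with $\ker\Rd\oplus s(\cS)$. With this identification, the map $f\mapsto(f',c'')$ is the identity on $\ker\Rd$, and it is $c\mapsto(c',c'')$ on $s(\cS)$. It is thus an isomorphism from $\cA$ onto $\cA\oplus s(\cS)$. We obtain $Q_\hbar$ by composing it with the shear $(f,c)\mapsto(f,\mathsf{D}_\hbar f+c)$, and then with $\Xi$. All these maps and their inverses are leafwise and preserve adjoints. This proves Assertions (1) and (2).

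We have $1-\theta_j\leq2\varepsilon j$ for all $j$. So $\varepsilon^{-1}(c'-c)$ and $\varepsilon^{-1}c''$ stay bounded in $s(\cS)$ when $f$ stays bounded in $\cA$. Assertion (3) follows from the continuity of $\Wr$, Assertion (2) of Proposition (\ref{psi-prop}), and the bound $\|v_j\|\leq2$. Last, if $f$ is a Casimir function, then $\Rd f=0$ and $\mathsf{D}_\hbar f=0$.
\end{proof}

\section{A leaf-preserving quantization theorem}

It remains to identify the ideals of $\A_\hbar$. We use the exactness of free groups: if $Y'$ is a closed invariant subset of a locally compact $\Gamma$-space $Y$, then the kernel of the restriction map from $(C_0(Y)\otimes\cO)\rtimes_r\Gamma$ to $(C_0(Y')\otimes\cO)\rtimes_r\Gamma$ is $(C_0(Y\setminus Y')\otimes\cO)\rtimes_r\Gamma$ \cite{KW99}.

\begin{lemma}\label{ideal-lemma}
Let $\hbar\in(0,1]$. For a closed saturated set $Y$, let $\J_\hbar(Y)$ be the set of elements of $\A_\hbar$ which vanish on $Y$. Then $Y\mapsto\J_\hbar(Y)$ is a bijection onto the set of closed ideals of $\A_\hbar$. Its inverse sends an ideal to its common zero set.
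\end{lemma}

\begin{proof}
The set $\J_\hbar(Y)$ is the kernel of the restriction map $\A_\hbar\to\B(Y)$. It contains $C_0(M\setminus Y)$, so its zero set is $Y$. We must show that every closed ideal $\J$ of $\A_\hbar$ has this form.

We first study $\J'=\J\cap\B(U)$, by means of Powers' averaging argument \cite{Powers75}. If $z$ is one of the free generators of $\Gamma$, and $\gamma$ is not a power of $z$, then $\frac1N\sum_{k=1}^Nz^k\gamma z^{-k}$ tends to $0$ in $C_r^*(\Gamma)$. The multipliers $z_1$ and $z_2$ commute with $C_0(U)\otimes\cO$. Averaging with $z_1$, and then with $z_2$, therefore shows that the canonical conditional expectation $\mathbb{E}$ onto $C_0(U)\otimes\cO$ maps $\J'$ into itself.

As $\cO$ is simple, $\J'\cap(C_0(U)\otimes\cO)=C_0(V)\otimes\cO$ for some open invariant set $V\subseteq U$. The relatively closed set $U\setminus V$ is invariant under the flows of all the $\rho_\alpha H_j$ at rational times, hence at all times. These fields span the tangent spaces of the leaves, so $V$ is saturated. If $x\in\J'$, then $\mathbb{E}(x^*x)$ vanishes on $U\setminus V$. The expectation of $\B(U\setminus V)$ is faithful, so $x$ vanishes on $U\setminus V$. By exactness, $\J'=\B(V)$.

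Now let $Y$ be the common zero set of $\J$, which is closed. We have $C_0(V)\subseteq\J$ and $C_0(U)\J\subseteq\B(V)$, so $Y\cap U=U\setminus V$. Thus $Y$ is saturated, and $\J\subseteq\J_\hbar(Y)$. These two ideals have the same intersection $\B(V)$ with $\B(U)$. They also have the same image in $\A_\hbar/\B(U)=C_0(M\setminus U)$, namely the ideal with zero set $Y\setminus U$. They are therefore equal.
\end{proof}

Our main result is:

\begin{theorem}\label{main-thm}
Every Poisson manifold $M$ admits a flabby, leaf-preserving strict deformation quantization over $[0,1]$. It is defined on a Fr\'echet algebra $\cA$ of smooth functions, equal to $C^\infty(M)$ when $M$ is compact, and it has the following properties.
\begin{enumerate}
\item Each product $\times_\hbar$ is continuous on $\cA$, and for all $f,g\in\cA$:
\begin{equation*}
\left\|f\times_\hbar g-fg-\tfrac{i\hbar}{2}\{f,g\}\right\|_\hbar=o(\hbar)\text{.}
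\end{equation*}
\item For each closed saturated set $Y$, the space $\cI_Y=\{f\in\cA:f|_Y=0\}$ is a *-ideal for every $\times_\hbar$. Its closure $\J_\hbar(Y)$ in the completion $\A_\hbar$ satisfies $\J_\hbar(Y)\cap\cA=\cI_Y$.
\item For each closed saturated set $Y$, the quotients $\A_\hbar/\J_\hbar(Y)$ form a continuous field over $[0,1]$, whose fiber at $0$ is $C_0(Y)$.
\item For $\hbar>0$, the map $Y\mapsto\J_\hbar(Y)$ is an order reversing bijection from the closed saturated subsets of $M$ onto the closed ideals of $\A_\hbar$.
\item If $u\in\cA$ is a Casimir function, then $u\times_\hbar f=f\times_\hbar u=uf$ for all $f\in\cA$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\hbar\in(0,1]$ and $f,g\in\cA$, we use Lemma (\ref{thickening-lemma}) to define:
\begin{equation*}
f\times_\hbar g=Q_\hbar^{-1}\left(Q_\hbar(f)Q_\hbar(g)\right)\quad\text{and}\quad\|f\|_\hbar=\|Q_\hbar(f)\|\text{.}
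\end{equation*}
By Lemma (\ref{algebra-lemma}), these are a continuous associative product and a C*-norm, and $Q_\hbar$ identifies the completion with our algebra $\A_\hbar$. By Proposition (\ref{psi-prop}) and Assertion (3) of Lemma (\ref{thickening-lemma}), we have:
\begin{equation}\label{limit-eq}
\lim_{\hbar\to0}\|Q_\hbar(f)-f\|=0\text{,}
\end{equation}
and $Q_\hbar(f)Q_\hbar(g)-Q_\hbar(fg)=\frac{i\hbar}{2}\{f,g\}+o(\hbar)$. Applying Expression (\ref{limit-eq}) to $\{f,g\}$ gives Assertion (1), and with it the commutator condition of Definition (\ref{sdq-def}).

Since $Q_\hbar$ and its inverse are leafwise, $Q_\hbar(\cI_Y)$ is exactly the set of elements of $\cB_\hbar$ which vanish on $Y$. This set is a *-ideal of $\cB_\hbar$ with zero set $Y$. By Lemma (\ref{ideal-lemma}), its closure is the set of all elements of $\A_\hbar$ which vanish on $Y$. This proves Assertions (2) and (4). The closure of a leaf $L$ is saturated, since it is invariant under Hamiltonian flows, and $\cI_L=\cI_{\overline{L}}$. As $\cA$ contains $C_c^\infty(M)$, the zero set of $\cI_L$ is $\overline{L}$. So the leaves are preserved.

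We now prove Assertion (3); the case $Y=M$ is the continuity required by Definition (\ref{sdq-def}). The quotient $\A_\hbar/\J_\hbar(Y)$ embeds in $\B(Y)$. We must show that $\|x_\hbar\|$ is continuous in $\hbar$ whenever $x_\hbar\in\B(Y)$ is a fixed noncommutative polynomial, with no constant term, in the restrictions of finitely many $Q_\hbar(f)$.

At $\hbar=0$, this follows from Expression (\ref{limit-eq}), since $C_0(Y)$ is a C*-subalgebra of $\B(Y)$. Let $a\in(0,1)$. Our actions depend continuously on $\hbar$, so they define an action of $\Gamma$ on $[a,1]\times Y$. By Assertion (2) of Lemma (\ref{thickening-lemma}), the family $(x_\hbar)_{\hbar\geq a}$ comes from an element of:
\begin{equation*}
\left(C_0([a,1]\times Y)\otimes\cO\right)\rtimes_r\Gamma\text{.}
\end{equation*}
By exactness, the fibers of this $C([a,1])$-algebra are the algebras $\B(Y)$, so $\|x_\hbar\|$ is upper semicontinuous. It is also the supremum of the norms of $x_\hbar$ in the regular representations induced from the points of $Y$. The matrix coefficients of these representations are continuous in $\hbar$, so $\|x_\hbar\|$ is lower semicontinuous as well.

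Last, let $u\in\cA$ be a Casimir function, with value $u(L)$ on a leaf $L$. The function $uf-u(L)f$ vanishes on $L$, and therefore so does $Q_\hbar(uf)-uQ_\hbar(f)$. This holds for every leaf, so $Q_\hbar(uf)=uQ_\hbar(f)$. Since $Q_\hbar(u)=u$ is central in $\A_\hbar$, Assertion (5) follows.
\end{proof}

In particular, our quantization restricts to a strict deformation quantization of each closed Poisson submanifold of $M$. We also obtain the correspondence which the orbit method predicts.

\begin{corollary}
For every $\hbar\in(0,1]$, the map $L\mapsto\J_\hbar(\overline{L})$ induces a homeomorphism onto the primitive ideal space of $\A_\hbar$ from the space of symplectic leaves of $M$, with its quotient topology, once leaves with the same closure are identified.
\end{corollary}

\begin{proof}
As $\A_\hbar$ is separable, its primitive ideals are its proper closed prime ideals. By Theorem (\ref{main-thm}), these correspond to the nonempty closed saturated sets $Y$ which are not unions of two smaller such sets. The closure of a leaf has this property.

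Conversely, let $Y$ have this property. Then every nonempty, relatively open, saturated subset of $Y$ is dense in $Y$. The saturation of a relatively open set is relatively open, since the leaves are the orbits of a group of diffeomorphisms. By Baire's theorem, some point of $Y$ lies in the saturation of every nonempty member of a countable base of $Y$. The leaf through this point is dense in $Y$.

Our map is thus a bijection. On both sides, the closed sets are those of the form $\{L:L\subseteq Y\}$ with $Y$ closed and saturated, so it is a homeomorphism.
\end{proof}

Our results apply, for instance, to the dual of every real Lie algebra of finite dimension, whose leaves are the coadjoint orbits of the associated connected group. This includes the semisimple case, where differential tangential star products do not exist \cite{CGR96}.

We close with the limits of the construction. Our products are prescribed only to first order in $\hbar$. This cannot be improved to second order in general, since Hawkins \cite{Hawkins08} showed that the symplectic sphere has no second order quantization over an interval. Nor can we ask for equivariance, since the sphere has no $SO(3)$-invariant strict deformation quantization \cite{Rieffel89}. Finally, our algebras are large. Like those of Li, they contain a copy of $C_0(M)$, and their $K$-theory vanishes when $M$ is symplectic of positive dimension. We do not know which Poisson manifolds have a leaf-preserving quantization by stably finite C*-algebras.

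\end{document}
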